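# The homotopy limit problem for hermitian K-theory in residue characteristic two and for noncommutative algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that hermitian K-theory agrees 2-adically with the homotopy fixed points of algebraic K-theory for noetherian schemes that are regular at their points of residue characteristic 2, under the usual finiteness conditions. More generally, we prove this for coherent algebras with involution that are regular at those points. We deduce Bott periodicity and, for schemes, the hermitian Quillen–Lichtenbaum conjecture without inverting 2. The regularity hypothesis cannot be dropped: for a finite group $G$, the homotopy limit problem for $\mathbb Z[G]$ has a positive solution if and only if $|G|$ is odd.

## 1. Introduction

Let $\mathcal C$ be a stable $\infty$-category with a duality $D$, equipped with its symmetric Poincaré structure $\mathsf Q(x)=\hom(x,Dx)^{hC_2}$. Its Grothendieck–Witt spectrum, L-spectrum and connective K-spectrum form a cartesian square [C2]

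$$\begin{array}{ccc} GW(\mathcal C)&\longrightarrow& L(\mathcal C)\\ \downarrow&&\ \downarrow{\scriptstyle\Xi}\\ K(\mathcal C)^{hC_2}&\longrightarrow& K(\mathcal C)^{tC_2}.\end{array}\tag{1}$$

Thomason's *homotopy limit problem* [Th] asks whether the vertical maps are 2-adic equivalences, in analogy with $KO\simeq KU^{hC_2}$. Williams [Wi] conjectured this for rings with involution, commutative or not.

### Previous results

* For rings containing $\frac12$, Berrick, Karoubi and Østvær [BKØ] showed that Bott periodicity in K-theory passes to hermitian K-theory, up to an inverse-limit obstruction. They conjectured that the obstruction vanishes for rings of geometric nature and for group rings.
* Hu, Kriz and Ormsby [HKO] solved the problem for fields of characteristic 0 and finite virtual 2-cohomological dimension. Berrick, Karoubi, Schlichting and Østvær [BKSØ] extended this to schemes **on which 2 is invertible**. See [RSØ, He, BH] for motivic treatments.
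* With 2 not invertible, Calmès et al. solved the problem for perfect fields of characteristic 2 and for Dedekind rings whose fraction field is a number field [C3, Remark 3.1.6 and Theorem 2].
* The conjecture fails for some fields of infinite cohomological dimension and for some rings with vanishing K-theory [BKSØ, Remark 2.3].

To my knowledge, the problem was open for higher-dimensional schemes with points of characteristic 2, and for general noncommutative algebras finite over their centre, even with 2 invertible.

### New results

For a field $k$, put $\delta(k)=\mathrm{cd}_2\,k(\sqrt{-1})$ if $\operatorname{char}k\ne2$, and $\delta(k)=\log_2[k:k^2]$ if $\operatorname{char}k=2$. A finitely generated extension of transcendence degree $t$ raises $\delta$ by at most $t$. A separable algebraic extension does not raise it.

Call a scheme $X$ *admissible* if it is noetherian of finite Krull dimension, has an ample family of line bundles, and satisfies $\sup_x\delta(k(x))<\infty$. These are the hypotheses of [BKSØ] with the invertibility of 2 removed. Every quasi-projective scheme over $\mathbb Z$, or over a field with $\delta<\infty$, is admissible.

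An *algebra with involution* on $X$ is an $\mathcal O_X$-algebra $\mathcal A$, coherent as a module, with an $\mathcal O_X$-linear anti-involution. It need not be flat or commutative. We call $\mathcal A$ *regular at $x$* if

* every simple $\mathcal A_x$-module $S$ has finite projective dimension, and
* there is an integer $c$ such that $\operatorname{Ext}^i_{\mathcal A_x}(S,\mathcal A_x)=0$ for all simple $S$ and all $i\neq c$.

For $\mathcal A=\mathcal O_X$ this is ordinary regularity. It also holds for Azumaya algebras over regular schemes and for hereditary orders.

Write $\mathcal C^{[n]}$ for $\mathcal C$ with the Poincaré structure $\Sigma^n\mathsf Q$, and put $GW^{[n]}(\mathcal C)=GW(\mathcal C^{[n]})$.

**Theorem A.** *Let $\mathcal A$ be an algebra with involution on an admissible scheme $X$. Let $\mathcal C$ be one of the following.*

*(a) The category $\operatorname{Perf}(\mathcal A)$ with duality $R\mathcal Hom_{\mathcal A}(-,\mathcal A\otimes\mathcal L)$, where $\mathcal L$ is a line bundle and $\mathcal A$ is regular at every point of residue characteristic 2.*

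*(b) The category $D^b_{\rm coh}(\mathcal A)$ with duality $R\mathcal Hom_{\mathcal O_X}(-,\omega)$, where $\omega$ is a dualizing complex on $X$. No regularity is assumed.*

*Then, for all $n$, the maps*
$$GW^{[n]}(\mathcal C)\to K(\mathcal C^{[n]})^{hC_2}\qquad\text{and}\qquad L(\mathcal C)\to K(\mathcal C)^{tC_2}$$
*are 2-adic equivalences. If $X$ is an $\mathbb F_p$-scheme for some prime $p$, they are equivalences.*

In particular, the theorem covers all regular quasi-projective schemes over $\mathbb Z$. It also covers every ring with involution that is a finite algebra over a finitely generated commutative $\mathbb Z[\frac12]$-algebra: take for $X$ the spectrum of the fixed ring of its centre.

**Theorem B.** *In the situation of Theorem A, let $m=2^\nu$ and $N=\sup_x\delta(k(x))$.*

*(i) Any Adams self-map $\beta$ of the Moore spectrum $\mathbb S/m$ acts bijectively on $\pi_i(K(\mathcal C)/m)$ for all large $i$. If it does so for $i\ge e$, then it acts bijectively on $\pi_i(GW^{[n]}(\mathcal C)/m)$ for all $i\ge e$ and all $n$.*

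*(ii) In case (a) with $\mathcal A=\mathcal O_X$, the map from $GW^{[n]}(X,\mathcal L)/m$ to the value of its étale sheafification is bijective on $\pi_i$ for $i\ge N+2$.*

*(iii) If $X=\operatorname{Spec}R$ is regular, then the group completion of the groupoid of unimodular symmetric forms over $R$ has the same mod $m$ homotopy groups as $K(R)^{hC_2}$ in degrees $\ge\max(\dim R,1)$.*

Section 7 also deduces the group ring conjecture of [BKØ, Remark 8.2].

**Theorem C.** *Let $\mathcal O$ be the ring of integers of a number field, or a finite field of characteristic 2. Let $G$ be a finite group, and give $\mathcal O[G]$ the involution $g\mapsto g^{-1}$. Then $L(\mathcal O[G])\to K(\mathcal O[G])^{tC_2}$ is a 2-adic equivalence if and only if $|G|$ is odd.*

So Theorem A(a) fails without regularity, already for $\mathbb Z[t]/(t^2-1)$ and for $\mathbb F_2[\epsilon]/(\epsilon^2)$. I do not claim that it fails for every ring that is singular at 2.

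### Method

As in [BKSØ], we prove the fixed point theorem and periodicity together. Their conjunction is a boundedness property that passes to filtered colimits (§2). Localisation and dévissage then reduce regular schemes to fields (§§3–4). Applying the result to products of conics and to Weil restrictions of Severi–Brauer varieties settles simple algebras (§5). Singularities away from 2 are handled by a noncommutative form of Gabber rigidity (§6).

## 2. A boundedness criterion

We use the following facts about Poincaré categories. Facts (F1)–(F4) are from [C1, C2], and (F5)–(F6) are from [C4]. Let $\Delta(\mathcal C)$ be the common fibre of the vertical maps in (1).

**(F1)** There are fibre sequences $K_{hC_2}\to GW\to L$ and $GW^{[n-1]}\to K\to GW^{[n]}$. Both $L$ and $\Delta$ vanish on hyperbolic categories and turn the shift $[n]$ into $\Sigma^n$.

**(F2)** The functors $K$, $L$ and $GW$ preserve finite products and filtered colimits. Let $\mathcal C'\subset\mathcal C$ be thick and stable under $D$, and give $\mathcal C/\mathcal C'$ the left Kan extension of $\mathsf Q$. Then these functors, and hence $\Delta$, send $\mathcal C'\to\mathcal C\to\mathcal C/\mathcal C'$ to a fibre sequence.

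**(F3)** The group $L_n(\mathcal C)$ is the cobordism group of Poincaré objects of $\mathcal C^{[-n]}$. An object represents zero exactly when it has a Lagrangian. If the form on $x$ becomes null along $y\to x$, then surgery makes $x$ cobordant to the cofibre of $y\to\operatorname{fib}(x\to Dy)$.

**(F4)** For complexes over an additive category with duality, suspension identifies the shift $[2]$ with changing the sign of the double dual identification.

**(F5)** Call a Poincaré functor *dense* if it is fully faithful, preserves $\mathsf Q$, and becomes an equivalence on idempotent completions. If $\mathcal C\to\mathcal D$ is dense, the cofibre of $GW(\mathcal C)\to GW(\mathcal D)$ is $(K_0\mathcal D/K_0\mathcal C)^{hC_2}$.

**(F6)** The transformation $\Xi$ is lax symmetric monoidal.

A spectrum is *$d$-truncated* if its homotopy groups vanish above degree $d$. Let $V$ be the cofibre of an Adams map $v:\Sigma^8\mathbb S/2\to\mathbb S/2$. Its cells have dimensions $0,1,9,10$.

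**Definition.** For $d\ge10$, call $\mathcal C$ *$d$-bounded* if $GW^{[n]}(\mathcal C)\otimes V$ is $d$-truncated for every $n\in\mathbb Z$.

**Lemma 2.1.**

1. *$\mathcal C$ is $d$-bounded if and only if $K(\mathcal C)\otimes V$ is $d$-truncated and $\Delta(\mathcal C)\otimes V=0$.*
2. *Being $d$-bounded is preserved by shifts, finite products and filtered colimits, and passes in both directions along dense functors. If $\mathcal C/\mathcal C'$ is $d$-bounded, then $\mathcal C'$ is $d$-bounded if and only if $\mathcal C$ is.*
3. *Suppose $\mathcal C$ is a module over $\operatorname{Perf}(\mathbb Z)$ with its symmetric structure. If $\Delta(\mathcal C)\otimes V=0$, then $\Delta(\mathcal C)/2=0$.*

*Proof.* (1) Homotopy fixed points commute with $-\otimes V$ and preserve $d$-truncatedness. This gives "if". Conversely, let $\mathcal C$ be $d$-bounded. By (F1), $K\otimes V$ is $d$-truncated, and hence so is $K(\mathcal C^{[n]})^{hC_2}\otimes V$. Therefore $\Delta(\mathcal C^{[n]})\otimes V=\Sigma^n\Delta(\mathcal C)\otimes V$ is $d$-truncated for every $n$. This forces $\Delta(\mathcal C)\otimes V=0$.

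(2) This follows from (F2) and (F5). The cofibre in (F5) is 0-truncated, so its tensor product with $V$ is 10-truncated.

(3) Let $T=v^{-1}\mathbb S/2$. The spectrum $L(\mathbb Z)_{(2)}$ is a sum of Eilenberg–MacLane spectra [TW], so $L(\mathbb Z)\otimes T=0$. By (F6), both $L(\mathcal C)$ and $K(\mathcal C)^{tC_2}$ are $L(\mathbb Z)$-modules. Hence $\Delta\otimes T=0$. If $\Delta\otimes V=0$, then $v$ is invertible on $\Delta/2$, and so $\Delta/2\simeq\Delta\otimes T=0$. ∎

When 2 is not invertible, a quotient of a symmetric structure need not be symmetric. The next lemma gives a sufficient condition.

**Lemma 2.2.** *Let $\mathcal C$ have its symmetric structure, and let $\mathcal C'$ be thick and $D$-stable. Suppose each $x\in\mathcal C$ admits a tower $\cdots\to x_2\to x_1\to x$ such that:*

* *each $x_n\to x$ has cone in $\mathcal C'$;*
* *$\operatorname{colim}_n\hom(x_n,y)=0$ for all $y\in\mathcal C'$;*
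* *the spectra $\hom(x_n,Dx_n)$ are uniformly truncated.*

*Then the quotient structure on $\mathcal C/\mathcal C'$ is the symmetric one.*

*Proof.* The first two conditions give $\hom_{\mathcal C/\mathcal C'}(x,y)=\operatorname{colim}\hom(x_n,y)$ for all $y$. So the left Kan extension of $\mathsf Q$ has value $\operatorname{colim}\mathsf Q(x_n)$ at $x$. Homotopy fixed points commute with filtered colimits of uniformly truncated spectra. This value is therefore $\hom_{\mathcal C/\mathcal C'}(x,Dx)^{hC_2}$. ∎

## 3. Localisation and dévissage

The arguments of this section extend those used for Dedekind rings and regular schemes in [C3, CHN].

Let $\mathcal C(X)$ be either category in Theorem A, with no regularity assumed for now. For $Z\subset X$ closed, let $\mathcal C_Z$ consist of the objects supported on $Z$. For a point $z$, let $\mathcal C_z\subset\mathcal C(\operatorname{Spec}\mathcal O_{X,z})$ consist of the objects supported at the closed point.

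**Proposition 3.1.**

1. *For closed subsets $W\subset Z$, the functor $\mathcal C_Z/\mathcal C_W\to\mathcal C(X\setminus W)$ is fully faithful and preserves the Poincaré structures.*
2. *If every $\mathcal C_z$ is $d$-bounded, then so is $\mathcal C(X)$.*

*Proof.* The complex $\mathcal H(x,y)=R\mathcal Hom_{\mathcal A}(x,y)$ has coherent cohomology and is cohomologically bounded below.

(1) Using the ample family, write $W$ as the common zero set of sections $s_1,\dots,s_r$ of line bundles. Put
$$P_n=\operatorname{fib}\big(\mathcal O_X\to\operatorname{Kos}(s_1^n,\dots,s_r^n)\big),\qquad x_n=x\otimes P_n.$$
The duals $P_n^\vee$ are complexes of vector bundles in cohomological degrees $\ge0$. Their colimit is $Rj_*\mathcal O$, where $j:X\setminus W\to X$ is the inclusion. Hence the spectra
$$\hom(x_n,y)=R\Gamma(X,\mathcal H(x,y)\otimes P_n^\vee)$$
have colimit $\hom_{X\setminus W}(x,y)$, and the spectra
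$$\hom(x_n,Dx_n)=R\Gamma(X,\mathcal H(x,Dx)\otimes P_n^\vee\otimes P_n^\vee)$$
are uniformly truncated. Now apply Lemma 2.2.

(2) We show that $\mathcal C_Z$ is $d$-bounded by induction on $\dim Z$. Let $z_1,\dots,z_t$ be the generic points of $Z$. Let $\mathcal C'=\bigcup_W\mathcal C_W$, where $W$ runs through the closed nowhere dense subsets of $Z$. By induction and Lemma 2.1(2), $\mathcal C'$ is $d$-bounded.

By (1), the mapping spectra in $\mathcal C_Z/\mathcal C'=\operatorname{colim}_W\mathcal C_Z/\mathcal C_W$ are
$$\operatorname{colim}_W R\Gamma(X\setminus W,\mathcal H(x,y))=\prod_i\mathcal H(x,y)_{z_i}.$$
This is a filtered colimit of uniformly truncated spectra. Thus $\mathcal C_Z/\mathcal C'\to\prod_i\mathcal C_{z_i}$ is fully faithful and preserves $\mathsf Q$.

It is also dense. In the perfect case, $\mathcal C_{z_i}$ is generated as a thick subcategory by the stalk of $\mathcal A\otimes\operatorname{Kos}$, where $\operatorname{Kos}$ is a Koszul complex on sections cutting out the closure of $z_i$. In the coherent case it is generated by the simple modules, which extend to coherent modules supported on that closure. Lemma 2.1(2) completes the induction. ∎

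**Lemma 3.2 (dévissage).** *Let $\mathcal C$ have its symmetric structure and a bounded t-structure. Suppose that the heart is preserved by $D$ and that all its objects have finite length. Let $\mathcal S$ be the category of semisimple objects of the heart, and $\operatorname{Ch}^b(\mathcal S)$ its stable $\infty$-category of bounded complexes. Then the duality-preserving functor $\operatorname{Ch}^b(\mathcal S)\to\mathcal C$ induces equivalences on $K$, on $L$, and on all $GW^{[n]}$.*

*Proof.* For $K$, combine Quillen's dévissage [Qu] with the theorem of the heart [Ba]. By (F1), it remains to treat $L$. An even shift of the duality preserves a shifted heart, so it suffices to consider $L_1$ and $L_0$.

Let $x$ be a Poincaré object of $\mathcal C^{[-1]}$. The spectrum $\Sigma^{-1}\mathsf Q(\tau_{\ge0}x)$ is $(-1)$-truncated, and the dual of $\tau_{\ge0}x$ is $\tau_{\le-1}x$. So $\tau_{\ge0}x$ is a Lagrangian. Hence $L_1=0$ for both categories.

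Now let $x$ be a Poincaré object of $\mathcal C$. Surgery on $\tau_{\ge1}x$ replaces $x$ by $\pi_0x$. For $y$ in the heart we have $\pi_0\mathsf Q(y)=\operatorname{Hom}(y,Dy)^{C_2}$. We may therefore perform surgery on totally isotropic subobjects until none is left. Then every subobject $y$ satisfies $y\cap y^\perp=0$ and so splits off. Thus every class is represented by a form on an object of $\mathcal S$.

Suppose such a form $x$ has a Lagrangian $l\to x$ in $\mathcal C$. The exact sequence $\pi_0l\to x\to D\pi_0l$ shows that the image of $\pi_0l$ is a Lagrangian subobject, and this subobject lies in $\mathcal S$. These arguments apply to both categories, so the map on $L_0$ is bijective. ∎

**Corollary 3.3.** *Suppose that we are in the coherent case, or that $\mathcal A$ is regular at $z$. Let $B=\mathcal A_z/\operatorname{rad}\mathcal A_z$. Up to a shift in $n$, the spectra $GW^{[n]}(\mathcal C_z)$ are those of $\operatorname{Perf}(B)$ for a $k(z)$-linear duality on the category $\operatorname{mod}(B)$ of finitely generated modules.*

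*Proof.* In both cases $\mathcal C_z$ consists of all complexes whose total cohomology has finite length. A shift of $D$ preserves the finite length modules. This follows from local duality in the coherent case, and from the definition in the regular case. Apply Lemma 3.2. ∎

## 4. Fields and regular schemes

Let $B$ be a central simple algebra over a field $E$. A duality on $\operatorname{mod}(B)$ induces an automorphism $\tau$ of $E$ with $\tau^2=1$.

**Lemma 4.1.** *Up to a shift, the Poincaré category $\operatorname{Perf}(B)$ depends only on $\tau$ and on the Brauer class of $B$.*

*Proof.* Two dualities with the same $\tau$ differ by an $E$-linear autoequivalence of $\operatorname{mod}(B)$. By Skolem–Noether it is isomorphic to the identity. The two double dual identifications then differ by a scalar $\varepsilon$ with $\varepsilon\tau(\varepsilon)=1$, which can be modified by any $\lambda/\tau(\lambda)$. If $\tau\ne1$, Hilbert 90 lets us take $\varepsilon=1$. If $\tau=1$, then $\varepsilon=\pm1$ and (F4) applies. ∎

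**Proposition 4.2.** *If $F$ is a field with $\delta(F)\le N$, then $\operatorname{Perf}(F)$ is $(N+10)$-bounded.*

*Proof.* Suppose $\operatorname{char}F\ne2$. Then $\Delta(F)/2=0$ by [HKO] and [BKSØ, Theorem 2.2]. The Quillen–Lichtenbaum theorem [RØ] says that $v$ is bijective on $\pi_i(K(F)/2)$ for $i>N$. Apply Lemma 2.1(1).

Now let $\operatorname{char}F=2$. Let $I$ be the fundamental ideal of the Witt ring $W(F)$ of symmetric bilinear forms. We use the following known results.

* The groups $K^M_n(F)$ and $K_n(F)$ have no 2-torsion, and $K_n^M(F)/2\cong K_n(F)/2$ [Iz, GL].
* The map $\{a_1,\dots,a_n\}\mapsto\prod(\langle a_i\rangle-1)$ is an isomorphism $K^M_n(F)/2\cong I^n/I^{n+1}$ [Ka].
* $I^n=0$ for $n>N$ [Mi].

Thus $K_n(F)$ is uniquely 2-divisible for $n>N$, and $K(F)\otimes V$ is $(N+10)$-truncated. It remains to show that $\Xi$ is an equivalence. It is 2-periodic by (F4). The proof of Lemma 3.2 gives $L_0(F)=W(F)$ and $L_1(F)=0$.

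Filter $K(F)^{tC_2}$ by the spectra $(\tau_{\ge n}K(F))^{tC_2}$. This filtration is multiplicative, and its terms vanish for $n>N$. The duality acts on $K_1(F)=F^\times$ by inversion, and hence on symbols of length $n$ by $(-1)^n$. The $n$-th layer therefore has homotopy groups
$$\widehat H^{\,n-i}(C_2;K_nF)=\widehat H^{\,n-i}(C_2;K^M_nF)=\begin{cases}K_n^M(F)/2& i\text{ even},\\0& i\text{ odd}.\end{cases}$$
So $K(F)^{tC_2}$ has no odd homotopy, and its $\pi_0$ has a finite multiplicative filtration with graded pieces $K^M_n(F)/2$.

The associated graded ring is $K_*^M(F)/2$ with its usual product. Indeed, the $n$-th power of the generator of $\widehat H^1(C_2;\mathbb Z_{\rm sign})$ generates $\widehat H^n(C_2;\mathbb Z_{\rm sign}^{\otimes n})$.

The ring map $\Xi$ sends $I$ into filtration 1, and hence $I^n$ into filtration $n$. The groupoid $BF^\times$ of lines maps by an equivariant equivalence onto the rank one component of $\Omega^\infty\tau_{\le1}K(F)$. Its homotopy fixed points are the forms $\langle a\rangle$. Hence $\Xi(\langle a\rangle-1)$ has class $a$ in $\widehat H^1(C_2;F^\times)=F^\times/2$.

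By multiplicativity, the composite
$$K_n^M(F)/2\cong I^n/I^{n+1}\xrightarrow{\ \Xi\ }K_n^M(F)/2$$
is the identity for every $n$. Both filtrations are finite, so $\pi_0\Xi$ is bijective. ∎

Combining Proposition 3.1, Corollary 3.3, Lemma 4.1 and Proposition 4.2 gives the following.

**Corollary 4.3.** *Let $Y$ be a regular admissible scheme with $\delta(k(y))\le N$ for all $y$. Then $\operatorname{Perf}(Y)$, with duality valued in any line bundle, is $(N+10)$-bounded.*

## 5. Simple algebras

**Proposition 5.1.** *Let $k$ be a field with $\delta(k)\le N$. Let $B$ be a semisimple $k$-algebra of dimension at most $g$, with a $k$-linear duality on $\operatorname{mod}(B)$. Then $\operatorname{Perf}(B)$ is $(N+g+10)$-bounded.*

*Proof.* The K-theory of each simple factor is a retract of the K-theory of its Severi–Brauer variety [Qu, §8], which has dimension less than $g$. By Corollary 4.3, $K(B)\otimes V$ is $(N+g+10)$-truncated.

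It remains to prove that $\Delta(B)\otimes V=0$. Two factors exchanged by the duality form a hyperbolic category, so we may assume $B$ is simple. Let $E$ be its centre, $\tau$ the induced automorphism, and $F=E^\tau$. By Lemma 4.1, it suffices to treat one duality inducing $\tau$ on one algebra in the Brauer class of $B$.

**Case 1: $\tau=1$.** Here $2[B]=0$ in $\operatorname{Br}(F)$. So $B$ is Brauer equivalent to a tensor product $B_1\otimes\dots\otimes B_r$ of quaternion algebras. This is Merkurjev's theorem in characteristic $\neq2$ and Albert's in characteristic 2 [GS]. We induct on $r$. The case $r=0$ is Proposition 4.2.

Let $X_i$ be the conic of $B_i$, and take the nonsplit extension
$$0\to\omega_{X_i}\to\mathcal E_i\to\mathcal O_{X_i}\to0.$$
Geometrically, $\mathcal E_i\cong\mathcal O(-1)^2$. We have $\operatorname{End}\mathcal E_i=B_i$ and $\mathcal E_i^\vee\otimes\omega_{X_i}\cong\mathcal E_i$.

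Let $Y=\prod X_i$, with duality valued in $\omega_Y$. For $I\subset\{1,\dots,r\}$, let $\mathcal E_I$ be the tensor product of the pullbacks of the $\mathcal E_i$ with $i\in I$. By base change to $(\mathbb P^1)^r$ and the Künneth formula:

* the $\mathcal E_I$ generate $\operatorname{Perf}(Y)$;
* $\hom(\mathcal E_I,\mathcal E_J)=0$ unless $J\subset I$;
* $\hom(\mathcal E_I,\mathcal E_I)$ is the algebra $B_I=\bigotimes_{i\in I}B_i$ in degree 0.

The extensions above show that $D\mathcal E_I$ is represented by a complex with terms $\mathcal E_J$, $J\supset I$. In this complex $\mathcal E_I$ occurs once, in degree $r-|I|$.

Let $\mathcal D_j$ be the thick subcategory generated by the $\mathcal E_I$ with $|I|\ge j$. It is $D$-stable. It has a semiorthogonal decomposition into $\mathcal D_{j+1}$ and the subcategory generated by the $\mathcal E_I$ with $|I|=j$, and there are no nonzero maps from the latter to $\mathcal D_{j+1}$. Lemma 2.2, applied with constant towers, gives
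$$\mathcal D_j/\mathcal D_{j+1}\simeq\prod_{|I|=j}\operatorname{Perf}(B_I).$$
Each factor carries the symmetric structure of a shift of an $F$-linear duality on $\operatorname{mod}(B_I)$.

By induction, $\Delta\otimes V$ vanishes on these quotients for $j<r$. By Corollary 4.3, it vanishes on $\mathcal D_0=\operatorname{Perf}(Y)$. By (F2), it therefore vanishes on $\mathcal D_r=\operatorname{Perf}(B_1\otimes\dots\otimes B_r)$.

**Case 2: $\tau\ne1$.** The endomorphism algebra of a nonzero hyperbolic form has an involution of the second kind. Hence $\operatorname{cor}_{E/F}[B]=0$ and $\tau^*[B]=-[B]$ [KMRT, §3]. Replacing $B$ by a matrix algebra, we may assume its degree is even, say $n=2a$.

Take a Severi–Brauer variety $S$ over $E$ with a vector bundle $\mathcal G$ such that $\operatorname{End}\mathcal G=B$ and, geometrically, $\mathcal G\cong\mathcal O(1)^n$. Let $Y=R_{E/F}S$ be its Weil restriction. Then $Y_E=S\times\tau^*S$, and $Y$ is geometrically $\mathbb P^{n-1}\times\mathbb P^{n-1}$.

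The obstruction to descending $\mathcal O(1,1)$ to $Y$ is $\operatorname{cor}_{E/F}[B]=0$. So it descends to a line bundle $\mathcal L$. Give $\operatorname{Perf}(Y)$ the duality valued in $\mathcal L^{n-1}$.

For $0\le i,j<n$, let $\mathcal E_{ij}$ be the direct image on $Y$ of $\mathcal G^{\otimes i}\boxtimes\tau^*\mathcal G^{\otimes j}$. Geometrically it is a sum of copies of $\mathcal O(i,j)$ and $\mathcal O(j,i)$. Let $\mathcal P_s$ be the thick subcategory generated by the $\mathcal E_{ij}$ with $i+j=s$. By base change and Beilinson's theorem, the $\mathcal P_s$ form a semiorthogonal decomposition of $\operatorname{Perf}(Y)$, with
$$\hom(\mathcal P_s,\mathcal P_t)=0\ \text{ for }s>t,\qquad D\mathcal P_s=\mathcal P_{2n-2-s}.$$

Put $\mathcal P=\mathcal P_{n-1}$. Let $\mathcal P_+$ and $\mathcal P_-$ be generated by the $\mathcal P_s$ with $s>n-1$ and $s<n-1$ respectively. The quotient $\operatorname{Perf}(Y)/\mathcal P$ has a semiorthogonal decomposition into $\mathcal P_+$ and $\mathcal P_-$, which the duality exchanges. Its K-theory is thus an induced $C_2$-spectrum, whose Tate construction is zero.

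For $x\in\mathcal P_+$ we have $\hom(x,\mathcal P)=0$, so the quotient Poincaré structure takes the value $\mathsf Q(x)=0$ at $x$. Hence the $\mathcal P_+$-component of any Poincaré object of the quotient, in any shift, is a Lagrangian. So the L-theory of the quotient vanishes too. By Corollary 4.3,
$$\Delta(\mathcal P)\otimes V\simeq\Delta(\operatorname{Perf}Y)\otimes V=0.$$

The bundles $\mathcal E_{ij}$ with $i+j=n-1$ and $i>j$ are mutually orthogonal, and each generates a $D$-stable direct factor of $\mathcal P$. The endomorphism algebra of $\mathcal E_{a,a-1}$ is concentrated in degree 0. It is central simple over $E$, of class
$$a[B]+(a-1)\tau^*[B]=[B].$$
The duality preserves the vector bundles in this factor, which form its module category. It acts on the centre by $\tau$, because geometrically it exchanges $\mathcal O(a,a-1)$ and $\mathcal O(a-1,a)$. Therefore $\Delta(B)\otimes V=0$. ∎

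## 6. Rigidity for finite algebras

**Theorem 6.1.** *Let $(R,\mathfrak m,k)$ be a noetherian henselian local ring containing $\frac12$. Let $A$ be a finite $R$-algebra with Jacobson radical $J$. Then $K(A)/2\to K(A/J)/2$ is an equivalence. If $A$ has an $R$-linear involution, then $L(A)\to L(A/J)$ is an equivalence.*

For commutative $A$, the first assertion is Gabber's theorem [Ga]; see [NR] for an equivariant version. Our proof combines the transfer method of Suslin, Gabber and Gillet–Thomason [Ga, GT] with simplicial resolutions as in [CMM]. The compactification in Step 1 below follows the contraction argument of [BLR, §6.7].

**Lemma 6.2.** *Let $R$ and $A$ be as above and $S=\operatorname{Spec}R$. Let $C\to S$ be a smooth affine curve with sections $s_0,s_1$ that agree at the closed point. Then*
$$s_0^*=s_1^*:\ \pi_*\big(K(A\otimes_R\mathcal O(C))/2\big)\to\pi_*(K(A)/2).$$

*Proof.* **Step 1: a compactification.** Shrink $C$ so that its closed fibre $C_k$ is irreducible. Let $\overline C$ be a projective closure of $C$ over $S$, and let $H=s_0(S)$, a Cartier divisor on $\overline C$.

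Since $H$ is affine, the maps $H^1(\overline C,\mathcal O(nH))\to H^1(\overline C,\mathcal O((n+1)H))$ are surjective. These are finite $R$-modules, so the maps are eventually bijective. Hence some $\mathcal O(nH)$ with $n>0$ has a section that is nowhere zero on $H$. Together with the canonical section, it defines a map $f:\overline C\to\mathbb P^1_S$ with polar divisor $nH$.

Let $\overline C\to\widetilde C\to\mathbb P^1_S$ be the Stein factorisation. Let $C'\subset C$ be the open set of points that are isolated in their fibres under $f$. It contains $C_k$, because $f$ is nonconstant on $C_k$. It therefore contains both sections.

By Zariski's main theorem, $C'$ maps isomorphically onto an open subset of $\widetilde C$, and is the full preimage of that subset. So $\widetilde C$ is a projective compactification of the quasi-affine scheme $C'$, and $H\subset C'$ is ample on $\widetilde C$. Put $Z=\widetilde C\setminus C'$, and let $j:C'\to\widetilde C$ be the inclusion.

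**Step 2: divisors.** Let $T$ be $S$ or $\mathbb A^1_S$. Consider a section of a line bundle on $\widetilde C_T$ that is nowhere zero on $Z_T$. Its zero scheme is proper and quasi-affine over $T$, hence finite. Being locally principal in a smooth curve, it is a relative effective Cartier divisor, finite and flat over $T$.

Let $\operatorname{Pic}(\widetilde C,Z)$ be the group of line bundles on $\widetilde C$ with a trivialisation on $Z$. Each finite flat divisor $E\subset C'$ defines a class $[E]$ in it. By Serre vanishing, after twisting by $\mathcal O(nH)$ for large $n$, any given trivialisation extends to a global section. So every class has the form $[E]-n[H]$.

Let $\mathcal U$ be the kernel of $\mathbb G_{m,\widetilde C}\to\mathbb G_{m,Z}$ on the étale site. The Kummer sequence $0\to j_!\mu_4\to\mathcal U\xrightarrow{4}\mathcal U\to0$ gives an injection
$$\operatorname{Pic}(\widetilde C,Z)/4\hookrightarrow H^2(\widetilde C,j_!\mu_4)\cong H^2(\widetilde C_k,j_!\mu_4).$$
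The isomorphism is proper base change over the henselian base. The class $[s_0]-[s_1]$ vanishes on the closed fibre, so it is divisible by 4. Thus, for some $E$ and $n\ge0$,
$$[s_0+4nH]=[s_1+4E].\tag{2}$$

**Step 3: transfers.** For a finite flat divisor $E\subset C'$, the functor $-\otimes_{\mathcal O(C)}\mathcal O_E$ sends finitely generated projective $A\otimes\mathcal O(C)$-modules to finitely generated projective $A$-modules. Let $\varphi_E$ be the induced map on mod 2 K-groups. Then $\varphi_{s_i}=s_i^*$.

Line bundles on the semilocal scheme $E$ are trivial. So there is an $R$-split exact sequence
$$0\to\mathcal O_E\to\mathcal O_{E+E'}\to\mathcal O_{E'}\to0.$$
The additivity theorem gives $\varphi_{E+E'}=\varphi_E+\varphi_{E'}$.

Suppose $[E]=[E']$. Then $E$ and $E'$ are the zero schemes of sections $e,e'$ of one line bundle that agree on $Z$. By Step 2, the zero scheme of $(1-t)e+te'$ is finite and flat over $\mathbb A^1_S$. It defines a functor to projective $A[t]$-modules whose specialisations at $t=0,1$ induce $\varphi_E$ and $\varphi_{E'}$.

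Since $\frac12\in A$, the map $K(A)/2\to K(A[t])/2$ is an equivalence [We]. Hence $\varphi_E=\varphi_{E'}$. Mod 2 homotopy groups are killed by 4, so (2) gives $\varphi_{s_0}=\varphi_{s_1}$. ∎

*Proof of Theorem 6.1.* **K-theory.** For a set $T$, let $P(T)$ be the henselisation of the polynomial ring $R[T]$ at $(\mathfrak m,T)$. We first show that
$$K(A)/2\xrightarrow{\ \simeq\ }K(A\otimes_RP(T))/2.\tag{3}$$
By filtered colimits and induction, we may assume that $T$ has one element. Write $P=P(T)$. The zero section makes (3) split injective.

Every homotopy class in the target comes from an affine étale neighbourhood $C$ of the closed point of the zero section of $\mathbb A^1_R$. Apply Lemma 6.2 over $P$ to the two sections of $C_P$ given by the tautological map $\operatorname{Spec}P\to C$ and by $\operatorname{Spec}P\to\operatorname{Spec}R\to C$. This shows that the class comes from $A$, and proves (3).

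Consider henselian local $R$-algebras with local structure map and residue field $k$. The functor sending such an algebra to the underlying set of its maximal ideal has left adjoint $P(-)$. Let $P_\bullet\to k$ be the associated comonad resolution. Each $P_n$ has the form $P(T)$, and the simplicial set of maximal ideals is contractible.

Put $\overline A=A/\mathfrak mA$ and $I_\bullet=\ker(A\otimes P_\bullet\to\overline A)$. Then $\pi_0I_\bullet=0$. Each $I_n$ lies in the radical of $A\otimes P_n$, since this algebra is finite over the local ring $P_n$. We obtain an extension of simplicial groups
$$1\to 1+M_\infty(I_\bullet)\to GL(A\otimes P_\bullet)\to GL(\overline A)\to1.$$
The kernel is connected, and its homotopy groups are those of $M_\infty(I_\bullet)$, which are $\mathbb Z[\frac12]$-modules. Its classifying space is therefore $\mathbb F_2$-acyclic. So the second map in
$$BGL(A)\to|BGL(A\otimes P_\bullet)|\to BGL(\overline A)$$
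is an $\mathbb F_2$-homology isomorphism. By (3), applied in each simplicial degree, so is the first.

The kernel of $GL(\overline A)\to GL(A/J)$ has a finite filtration with uniquely 2-divisible abelian quotients, so it is $\mathbb F_2$-acyclic too. Hence the infinite loop map $BGL(A)^+\to BGL(A/J)^+$ is a mod 2 equivalence. Finally, $K_0(A)=K_0(A/J)$, because idempotents lift in finite algebras over henselian rings.

**L-theory.** The ring $A$ is semiperfect. So every perfect complex has a minimal model $x$, meaning that its differentials vanish modulo $J$. Since $\frac12\in A$, an $n$-dimensional Poincaré structure on $x$ is represented by a strictly symmetric chain map $x\to\Sigma^{-n}Dx$. By minimality this map is an isomorphism.

The subcomplex in cohomological degrees $>n/2$ is isotropic. Surgery on it leaves only the term in degree $n/2$. Hence the odd L-groups of $A$ and $A/J$ vanish, and every even class is represented by a $\pm$-hermitian form on a projective module.

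Projective modules lift from $A/J$ to $A$. Forms lift too, by symmetrising an arbitrary lift. This proves surjectivity.

For injectivity, suppose that $(M,h)$ becomes zero in the L-theory of $A/J$. By the proof of Lemma 3.2, its reduction has a Lagrangian and so is hyperbolic. Thus $M$ carries a hyperbolic form $h'$ congruent to $h$ modulo $J$.

Write $h'=h(u-,-)$, where $u$ is self-adjoint and $u\equiv1$ modulo the radical of $\operatorname{End}M$. Hensel's lemma in the finite commutative $R$-algebra $R[u]$ gives a self-adjoint square root $w$ of $u$. Then $h'=h(w-,w-)$, so $h$ is hyperbolic. ∎

## 7. Proofs of Theorems A and B

*Proof of Theorem A.* Choose $N$ and $g$ such that $\delta(k(z))\le N$ and $\dim_{k(z)}\mathcal A\otimes k(z)\le g$ for all $z\in X$. Put $d=N+g+10$. We prove that $\mathcal C(X)$ is $d$-bounded, by induction on $\dim X$ with $N$ and $g$ fixed. By Proposition 3.1(2), it suffices to treat each $\mathcal C_z$.

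In case (b), and in case (a) when $\operatorname{char}k(z)=2$, this follows from Corollary 3.3 and Proposition 5.1.

There remains case (a) with $\operatorname{char}k(z)\ne2$. Let $R$ be the henselisation of $\mathcal O_{X,z}$, let $A=\mathcal A_z\otimes R$, and let $U$ be the punctured spectrum of $R$. Henselisation does not change $\mathcal C_z$: its mapping spectra have homotopy groups of finite length, and it is generated by a Koszul complex.

By Theorem 6.1 and (F1), we have $GW^{[n]}(A)/2\simeq GW^{[n]}(A/J)/2$ for all $n$. So $\operatorname{Perf}(A)$ is $d$-bounded by Proposition 5.1.

The scheme $U$ is quasi-affine, has dimension less than $\dim X$, and has 2 invertible. Its residue fields are separable algebraic over residue fields of $X$. By induction, $\operatorname{Perf}(A|_U)$ is $d$-bounded.

Since $A|_U$ generates this category, Proposition 3.1(1) shows that $\operatorname{Perf}(A)/\mathcal C_z\to\operatorname{Perf}(A|_U)$ is dense. By Lemma 2.1(2), $\mathcal C_z$ is $d$-bounded. This completes the induction.

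Lemma 2.1(1) and (3) now give $\Delta(\mathcal C)/2=0$, which is the first assertion. Over $\mathbb F_p$, the homotopy groups of $L(\mathcal C)$ and $K(\mathcal C)^{tC_2}$ are $W(\mathbb F_p)$-modules, so they are killed by 4. Then 2 is both nilpotent and invertible on $\pi_*\Delta(\mathcal C)$, and $\Delta(\mathcal C)=0$. ∎

*Proof of Theorem B.* (i) The cofibre of $\beta$ is a finite 2-primary complex of type 2. By the Hopkins–Smith thick subcategory theorem, it lies in the thick subcategory generated by $V$. Its tensor product with $K(\mathcal C)$ is therefore truncated, so $\beta$ is bijective in large degrees.

Suppose $\beta$ is bijective in degrees $\ge e$. Put $E=K(\mathcal C^{[n]})/m$, and let $\Phi$ be the fibre of the equivariant map $\beta:E\to\Sigma^{-|\beta|}E$. Then $\Phi$ is $(e-1)$-truncated, and $\pi_{e-1}\Phi\to\pi_{e-1}E$ is injective.

It follows that $\Phi^{hC_2}$ is $(e-1)$-truncated and that $\pi_{e-1}\Phi^{hC_2}\subset\pi_{e-1}\Phi$. Hence $\pi_{e-1}\Phi^{hC_2}\to\pi_{e-1}E^{hC_2}$ is injective. So $\beta$ is bijective in degrees $\ge e$ on $E^{hC_2}\simeq GW^{[n]}(\mathcal C)/m$.

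(ii) Work on separated étale $X$-schemes of finite type, to all of which Theorem A applies. By the Quillen–Lichtenbaum theorem of Clausen and Mathew [CM, Theorem 1.2], the fibre of $K/m\to(K/m)^{\text{ét}}$ is an $N$-truncated presheaf. Hence so is the fibre $\Psi$ of
$$GW^{[n]}/m\simeq(K/m)^{hC_2}\to\big((K/m)^{\text{ét}}\big)^{hC_2}.$$
The target is an étale sheaf. So the fibre of $GW^{[n]}/m\to(GW^{[n]}/m)^{\text{ét}}$ equals the fibre of $\Psi\to\Psi^{\text{ét}}$, which is $N$-truncated.

(iii) The group completion is the connective cover of the genuine symmetric spectrum $GW^{\rm gs}(R)$, by a theorem of Hebestreit and Steimle (see the introduction of [C3]). The fibre of $GW^{\rm gs}(R)\to GW(R)$ is $(\dim R-3)$-truncated, by [C3, Theorem 6] and (F1). Reduce modulo $m$ and apply Theorem A. ∎

**The conjecture of [BKØ] for group rings.** Let $A$ be a ring as in Theorem A(a), with $\frac12\in A$. Assume, as in [BKØ], that cup product with their Bott element $b_K$ is bijective on mod $m$ K-groups in degrees $\ge e$.

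Their positive hermitian Bott element $b^+$ acts on $(K(A)/m)^{hC_2}$ through an equivariant map whose underlying map is $b_K$. The proof of (i) shows that $b^+$ is bijective on the hermitian groups in degrees $\ge e$.

The product of $b^+$ with the negative Bott element $b^-$ is nilpotent [BKØ, Proposition 3.9]. Hence the inverse system defined by $b^-$ is pro-zero, and its $\lim$ and $\lim^1$ vanish. In their terminology, $A$ is *hermitian regular*. Taking for $A$ a group ring over a ring of $S$-integers containing $\frac12$ proves the conjecture in [BKØ, Remark 8.2].

## 8. Proof of Theorem C

If $|G|$ is odd, then $\mathcal O[G]$ is a separable algebra, and hence regular, at every point of residue characteristic 2. Theorem A applies.

Now let $|G|$ be even, and suppose that $\Xi$ is a mod 2 equivalence for $A=\mathcal O[G]$. We derive a contradiction using a Wu class invariant, in the spirit of Ranicki's algebraic Wu classes and Weiss's visible L-theory [Ws].

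**Step 1: the groups $L_n(A)/2$ are finite.** The groups $K_i(A)$, $i\geq0$, are finitely generated [Ku, Chapter 7]. So $E=K(A)/2$ is connective with finite homotopy groups.

By [NS, Lemma I.2.6], we have $E^{tC_2}=\lim_r(\tau_{\le r}E)^{tC_2}$. Each term has finite homotopy groups, so $\pi_nE^{tC_2}$ is profinite. On the other hand, $\pi_n(L(A)/2)$ is countable, because $A$ is countable. A countable profinite group is finite. Hence $L_n(A)/2\subset\pi_n(L(A)/2)$ is finite.

The periodicity $L_n\cong L_{n+4}$ is given by $x\mapsto\Sigma^{-2}x$. So there is a constant $\ell$ with the following property.

> $(*)$ For every $n\ge0$, every class in $L_n(A)/2$ is represented by a bounded complex of projective modules in cohomological degrees $\le n/2+\ell$.

**Step 2: a homomorphism $w:L_n(A)/2\to H_n(G;k)$.** Here $k$ is a finite residue field of $\mathcal O$ of characteristic 2. We first change base to $k[G]$. We regard perfect $k[G]$-complexes as perfect $k$-complexes with $G$-action, so that the duality becomes the $k$-linear dual.

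The functor $y\mapsto\hom_k(y\otimes y,k)^{tC_2}$ on $\operatorname{Perf}(k)^{\rm op}$ is exact. It is therefore of the form $\hom_k(y,M)$, for a $k$-module spectrum $M$ with underlying spectrum $k^{tC_2}$. The group $\pi_0M$ has $|k|$ elements, so we can choose a $k$-linear map $M\to k$ that is bijective on $\pi_0$. This yields a natural transformation
$$\hom_k(y\otimes y,\Sigma^{-n}k)^{hC_2}\to\hom_k(y,\Sigma^{-n}k).$$

Taking homotopy $G$-fixed points, we associate to an $n$-dimensional Poincaré object $(x,q)$ a $k[G]$-linear map $\upsilon:x\to\Sigma^{-n}k$. Its dual under $q$ is a map $\upsilon^\vee:k\to x$, that is, an element of $\pi_0x^{hG}$. Since $x$ is perfect, the norm identifies this group with $\pi_0x_{hG}$. Define
$$w(x,q)=\upsilon_{hG}(\upsilon^\vee)\in\pi_0(\Sigma^{-n}k)_{hG}=H_n(G;k).$$

This is additive under orthogonal sums. If $l\to x$ is a Lagrangian, then $\upsilon|_l=0$ by naturality. Dually, $\upsilon^\vee$ lifts to the perfect complex $l$. Hence $w(x,q)=0$. So $w$ is well defined on $L_n(A)/2$.

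If $x$ is a bounded complex of projectives in cohomological degrees $<n$, then every map $x\to\Sigma^{-n}k$ is null. By $(*)$, it follows that **$w=0$ for all $n>2\ell$.**

**Step 3: $w\ne0$ for infinitely many $n$.** Let $Y$ be a closed connected oriented $n$-manifold with a map $f:Y\to BG$, and let $\widetilde Y$ be the associated $G$-cover. Cup product and evaluation on the fundamental class make $C^*(\widetilde Y;\mathcal O)$ an $n$-dimensional Poincaré object over $A$. This is the Mishchenko–Ranicki symmetric signature. Put $x=C^*(\widetilde Y;k)$.

Restrict the form along a class $u\in H^n(\widetilde Y;\mathbb F_2)$, viewed as a map $\Sigma^{-n}k\to x$. The resulting Tate class is
$$\langle u\cup_nu,[\widetilde Y]\rangle=\langle Sq^0u,[\widetilde Y]\rangle=\langle u,[\widetilde Y]\rangle.$$
This is nonzero for suitable $u$, so $\upsilon\ne0$.

Poincaré duality gives $x\simeq\Sigma^{-n}C_*(\widetilde Y;k)$. Since $H^0(Y;k)=k$, the map $\upsilon$ is a nonzero multiple of the augmentation. Likewise, $\upsilon^\vee\in\pi_0x_{hG}=H_n(Y;k)$ is a nonzero multiple of $[Y]$. Therefore $w(x,q)$ is a nonzero multiple of $f_*[Y]\in H_n(G;k)$.

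Since $|G|$ is even, $H_n(G;\mathbb Z)/2\neq0$ for infinitely many $n$ [Sw]. These groups inject into $H_n(G;k)$. Moreover, an odd multiple of every integral homology class is represented by a closed oriented manifold [CF, §15]. So for infinitely many $n$ there is a connected $Y$ with $f_*[Y]\ne0$ in $H_n(G;k)$. This contradicts Step 2. ∎
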